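\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{relsize}
\usepackage[bbgreekl]{mathbbol}
\usepackage{amsfonts}
\DeclareSymbolFontAlphabet{\mathbb}{AMSb}
\DeclareSymbolFontAlphabet{\mathbbl}{bbold}
\newcommand{\Prism}{{\mathlarger{\mathbbl{\Delta}}}}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
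\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\AH}{AH}

\title{Integral prismatic crystals for arbitrary Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$, with $p$ odd. We prove that every $p$-adic representation of $G_K$, and every family of them over a complete local ring, is the \'etale realization of a prismatic crystal in vector bundles on $\cO_K$ after a finite flat extension of coefficients. No Hodge-theoretic hypothesis is needed, and the extension of coefficients cannot be avoided. We also prove that every nearly de Rham representation comes from an integral prismatic crystal, and that the \'etale and de Rham realizations can be prescribed independently when the Sen weights of the latter are close to integers. The main point is that the quadratic obstruction to extending a crystal across the Hodge--Tate divisor has infinite rank.
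\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Crystals on the prismatic site of Bhatt and Scholze \cite{BS22} specialize to the coefficient objects of the other $p$-adic cohomology theories. It is a basic problem to decide which objects arise in this way. We study this problem over the ring of integers $\cO_K$ of a finite extension $K/\Q_p$, with $p$ odd, and begin by recalling what is known.

\begin{defi}
For $*\in\{\cO_\Prism,\ \cO_\Prism[\frac1{\cI}]^\wedge_p,\ \cO_\Prism[\frac1p]^\wedge_{\cI}\}$, a $(*)$-crystal assigns to each prism $(A,I)\in(\cO_K)_\Prism$ a finite projective $*(A)$-module, compatibly with base change. In the three cases we speak of \emph{integral}, \emph{Laurent} and \emph{de Rham} crystals. An integral crystal $\fM$ has an \emph{\'etale realization} $\fM_\et=\fM[\frac1\cI]^\wedge_p$ and a \emph{de Rham realization} $\fM_\dR=\fM[\frac1p]^\wedge_\cI$.
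\end{defi}

Both realizations are related to representations of the absolute Galois group $G_K$. For the first one has the following theorem.

\begin{theorem}[\cite{BS23}, \cite{Wu21}, \cite{DL21}]\label{BS}
There is an equivalence $T\mapsto D(T)$ from finite free $\Z_p$-representations of $G_K$ to Laurent crystals $D$ equipped with an isomorphism $\varphi^*D\cong D$. The representation $T[\frac1p]$ is crystalline if and only if there is an integral crystal $\fM$ such that
\begin{itemize}
\item[(a)] $D(T)=\fM_\et$, and
\item[(b)] the Frobenius of $D(T)$ restricts to an isomorphism $(\varphi^*\fM)[\frac1\cI]\cong\fM[\frac1\cI]$.
\end{itemize}
\end{theorem}

For the second, fix a uniformizer $\pi$ with Eisenstein polynomial $E(u)$. A finite free $B_\dR^+$-representation of $G_K$ is \emph{nearly de Rham} if its Sen weights lie in $\Z+E'(\pi)^{-1}\fm_{\overline K}$. After work of Min--Wang \cite{MW21} and Gao \cite{Gao22} on Hodge--Tate crystals, Liu proved the full faithfulness in the next statement, and Gao--Min--Wang proved the whole of it.

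\begin{theorem}[\cite{Liu22}, \cite{GMW22}]\label{GMW}
Evaluation at $A_{\inf}$ is an equivalence from de Rham crystals to nearly de Rham representations.
\end{theorem}

We use Theorem \ref{GMW} to regard $\fM_\dR$ as a $B_\dR^+$-representation. These theorems do not determine the images of the two realization functors on integral crystals. Which $T$ satisfy (a) alone? Which nearly de Rham representations have an integral model? How are the two realizations of one crystal related?

One might expect (a) to restrict the Sen weights or the ramification of $T$. Our main result says that it does neither. Crystals with coefficients are defined in Section \ref{sec:crystals}; they are always locally free.

\begin{theorem}\label{main}
Let $\Lambda$ be a complete Noetherian local $\Z_p$-algebra with finite residue field, and let $T$ be a continuous representation of $G_K$ on a free $\Lambda$-module of rank $d$. There are a finite flat local $\Lambda$-algebra $\Lambda'$ and an integral crystal $\fM$ of rank $d$ with coefficients in $\Lambda'$ such that
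\[\fM_\et\cong D(T\otimes_\Lambda\Lambda').\]
One can take $\Lambda'=\Lambda$ if the residual representation satisfies $\Hom_{I_K}(\overline T,\overline T(1))=0$. In general one cannot, even for $\Lambda=\Z_p$ and $d=1$.
\end{theorem}

The theorem applies in particular to the universal framed deformation of any residual representation. It has the following consequences.

\begin{cor}\label{maincor}
\begin{enumerate}
\item For every finite free $\Z_p$-representation $T$ there is a finite extension $L/\Q_p$ such that $D(T\otimes\cO_L)$ is the \'etale realization of an integral crystal with coefficients in $\cO_L$. In particular $T^{\oplus m}$ satisfies \textup{(a)} for some $m\ge1$.
\item Every representation of $G_K$ on a finite free module over a finite local $\Z_p$-algebra is, after a finite flat extension of that algebra, the \'etale realization of a locally free prismatic $F$-crystal. That is, both \textup{(a)} and \textup{(b)} hold.
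\item If $K=\Q_p$, then every finite free \'etale $(\varphi,\Gamma)$-module has, after extending coefficients to some $\cO_L$, a basis in which $\Gamma$ acts through $\GL_d(\cO_L[[q-1]])$.
\end{enumerate}
\end{cor}

Thus, up to a change of coefficients, all of the crystalline condition in Theorem \ref{BS} lies in (b). For a general $T$, each reduction $\fM/p^i$ of the crystal in (1) is a locally free prismatic $F$-crystal, and these form a compatible system. Their heights are unbounded when $T[\frac1p]$ is not crystalline.

Our second result concerns the de Rham realization.

\begin{theorem}\label{maindR}
\begin{enumerate}
\item Every nearly de Rham representation is isomorphic to $\fM_\dR$ for an integral crystal $\fM$.
\item Let $L/\Q_p$ be finite. Let $T$ be any free $\cO_L$-representation of rank $d$, and let $W$ be a free $B_\dR^+\otimes_{\Q_p}L$-representation of rank $d$ with Sen weights in $\Z+\fm_{\overline K}$. There are a finite extension $L'/L$ and an integral crystal $\fM$ with coefficients in $\cO_{L'}$ such that
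\[\fM_\et\cong D(T\otimes_{\cO_L}\cO_{L'})\qquad\text{and}\qquad\fM_\dR\cong W\otimes_LL'.\]
\end{enumerate}
\end{theorem}

For a prismatic $F$-crystal the \'etale realization, with its Frobenius, determines the de Rham realization. Part (2) shows that this link disappears without (b). If $K/\Q_p$ is unramified, it applies to every nearly de Rham $W$. For ramified $K$ some restriction on $W$ is needed (Remark \ref{restriction}).

\begin{remark}
We compare these results with earlier work.
\begin{itemize}
\item With coefficients in a finite field, Theorem \ref{main} is easy (Lemma \ref{lattices}). It also follows, after enlarging the field, from the existence of crystalline lifts \cite{EG23}. Gao--Liu \cite{GL20} show that every torsion representation is a quotient of a crystalline lattice. This gives coherent models modulo each $p^i$, but neither local freeness nor a limit of finite rank.
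\item Min \cite{Min26} recovers crystalline deformation rings, up to $p$-power torsion, from finitely generated prismatic $F$-crystals of bounded height. He notes that locally free models are too restrictive to give a prorepresentable functor. By Corollary \ref{maincor}(2), once the height is unbounded and finite flat covers are allowed, locally free models exist for all deformations.
\item After inverting $p$, all representations give vector bundles on the analytic stacks of \cite{ALRS26}. Our results are about the usual integral site.
\item For particular $K$, or modulo a power of $\cI$, integral crystals have been described by ($q$-)connections \cite{BL22,GLQ23,Liu24}. We need only the cohomological shadow of such descriptions modulo $p$, which we prove for all $K$ in Lemma \ref{twoterm}.
\end{itemize}
\end{remark}

Here is the strategy. Let $\F$ be the residue field of the coefficients. The reduction $\overline D$ of $D(T)$ is a vector space over $\F((u))$ and contains a lattice $\overline M$ which is a crystal. We try to deform $\overline M$ along with $\overline D$, keeping control modulo $E^n$. When the determinant is fixed, the tangent and obstruction spaces are
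\[\cT=H^0(\fg/\fh),\qquad Q=H^1(\fg/\fh),\qquad\text{where }\fg=\mathfrak{sl}(\overline D),\quad\fh=E^n\,\mathfrak{sl}(\overline M).\]
We show that $Q$ is finite dimensional. It need not vanish, and the obstructions can be nonzero. We overcome them using the second order obstruction.

\begin{theorem}[Theorem \ref{quadratic}]
For every nonzero linear form $\lambda$ on $Q$, the composite of $\lambda$ with the second order obstruction $\cT\to Q$ is a quadratic form of infinite rank.
\end{theorem}

The arithmetic input is Tate's Euler characteristic formula, which forces $\cT$ to generate $\fg/\fh$. It follows that on a suitable subspace of $\cT$ the obstruction equations form a system of parameters. They then cut out a finite flat algebra over the coefficient ring, and the lattice extends over this algebra. For the determinant the quadratic obstruction vanishes. There we find a nonzero obstruction in some degree $p^j$, using Witt vectors and the fact that $K^{\mathrm{ur}}$ contains only finitely many $p$-power roots of unity.

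The need for a flat cover is reminiscent of the uniformization theorem of Drinfeld--Simpson \cite{DS95}. The description of a second order obstruction by a bracket is classical \cite{GM88}, as is the obstruction calculus that we use \cite{FM98}. The crystals we construct are not claimed to be unique or functorial.

\medskip
\textbf{Outline.} Section \ref{sec:crystals} introduces crystals with coefficients. Section \ref{sec:coh} studies their cohomology modulo $p$. Section \ref{sec:ext} proves the extension theorem. Section \ref{sec:rep} deduces the results above.

\medskip
\textbf{Notations and conventions.} Throughout, $p>2$ and $K/\Q_p$ is finite, with residue field $k$, ramification index $e$ and inertia group $I_K$. The polynomial $E(u)\in W(k)[u]$ is the monic minimal polynomial of $\pi$, and $\beta=E'(\pi)$. We write $\fS=W(k)[[u]]$. The elements $\pi^\flat,\varepsilon\in\cO_{\mathbb C_p}^\flat$ are compatible systems of $p$-power roots of $\pi$ and of primitive $p$-power roots of unity. For a complex $C$ with an endomorphism $\varphi$, we write $C^{\varphi=1}$ for the homotopy fibre of $\varphi-1$. We use local Tate duality and the local Euler characteristic formula \cite[Chapter VII]{NSW08}.

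\section{Prismatic crystals with coefficients}\label{sec:crystals}

\subsection{Stratification of crystals}
The Breuil--Kisin prism $(\fS,E)$ covers the final object of the topos of $(\cO_K)_\Prism$. Let $\fS^\bullet$ be its \v Cech nerve, let $p_0,\dots,p_i:\fS\to\fS^i$ be the structure maps, and put $u_j=p_j(u)$. We view $\fS^i$ as an $\fS$-algebra through $p_0$. We use the following facts; see \cite[Lemma 3.5]{DLMS24}, \cite[Section 2]{MW21} and \cite[Section 2.1]{Liu22}.
\begin{itemize}
\item The ring $\fS^i$ is $(p,E)$-complete. The maps $p_j$ are faithfully flat and $W(k)$-linear, and the $E(u_j)$ generate the same ideal.
\item The ring $\fS^i/E$ is the $p$-completed divided power polynomial algebra over $\cO_K$ in the variables $X_j=(u_0-u_j)/E(u_0)$, $1\le j\le i$. The cosimplicial ring $\fS^\bullet/E$ is the nerve of the group law $X+Y-\beta XY$.
\end{itemize}
We write $X=X_1\in\fS^1$.

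A \emph{coefficient ring} is a complete Noetherian local $W(k)$-algebra $R$ with finite residue field, usually denoted $\F$. For Artinian $R$ put
\[\fS^i_R=\fS^i\otimes_{W(k)}R,\qquad\cE^i_R=\fS^i_R[1/E].\]
The ring $\fS^i_R$ is $E$-complete and $E$-torsion free. The $R$-modules $\fS^i_R$, $\cE^i_R$ and $\cE^i_R/E^n\fS^i_R$ are flat, because $\fS^i/E$ is $p$-torsion free. For general $R$ we define $\fS^i_R$ and $\cE^i_R$ as the inverse limits over the Artinian quotients of $R$. We omit the index $i=0$.

\begin{defi}
A \emph{crystal over $R$} is a finite free $\fS_R$-module $\fM$ with an isomorphism $\fM\otimes_{p_1}\fS^1_R\to\fM\otimes_{p_0}\fS^1_R$ satisfying the cocycle condition. \emph{Laurent crystals over $R$} and \emph{crystals modulo $E^n$ over $R$} are defined in the same way with $\cE^\bullet_R$ and $\fS^\bullet_R/E^n$. We put $\fM_\et=\fM\otimes_{\fS_R}\cE_R$.
\end{defi}

For $R=W(k)$ we recover the notions of the introduction, by descent \cite[Proposition 2.7]{BS23}. In a basis, a stratification is an invertible matrix $U$ whose three images over $\fS^2_R$ (or $\cE^2_R$) satisfy
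\[U_{02}=U_{01}U_{12}.\]
We call $U$ a \emph{cocycle}. A change of basis $g$ replaces $U$ by
\[U^g=p_0(g)^{-1}\,U\,p_1(g).\]
For an $\fS_R$-module $M$ with a stratification, we write $C^\bullet(M)$ for its \v Cech--Alexander complex and $H^i(M)$ for the cohomology of this complex.

If $\Lambda$ is as in Theorem \ref{main}, then $W(k)\otimes_{\Z_p}\Lambda$ is a finite product of coefficient rings. A \emph{crystal of rank $d$ with coefficients in $\Lambda$} is a crystal of rank $d$ over each factor.

\subsection{Laurent crystals associated to representations}
The functor $D$ extends to an exact tensor functor on finitely generated $\Z_p$-representations. More precisely, \cite[Corollary 3.7]{BS23} identifies lisse $\Z_p$-complexes on $\operatorname{Spec}K$ with perfect complexes of Laurent crystals equipped with a Frobenius isomorphism. Taking maps from the unit object, we get
\begin{equation}\label{comparison}
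R\Gamma(G_K,V)\cong C^\bullet(D(V))^{\varphi=1}
\end{equation}
for every finite $\Z_p[G_K]$-module $V$. Passing to the unramified extension of $K$ with residue field $k'$ replaces $\fS^\bullet$ and $D(V)$ by their base changes to $W(k')$, compatibly with \eqref{comparison}.

If $T$ is free of rank $d$ over an Artinian $\Lambda$, then $D(T)$ is a Laurent crystal of rank $d$ with coefficients in $\Lambda$, and its formation commutes with extension of coefficients \cite[Theorem 1.1]{Min23}. For general $\Lambda$ we define $D(T)$ by passing to the limit.

\begin{defi}
Let $\F/k$ be a finite extension and $V$ a representation of $G_K$ over $\F$. Put $D_\F(V)=D(V)\otimes_{k\otimes_{\F_p}\F}\F$. A Laurent crystal over $\F$ is \emph{of Galois type} if it is isomorphic to some $D_\F(V)$.
\end{defi}

Each factor of the residual crystal $D(\overline T)$ is of Galois type. This property is preserved by extension of $\F$ and by passing to trace zero endomorphisms.

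\section{Absolute prismatic cohomology modulo \texorpdfstring{$p$}{p}}\label{sec:coh}

In this section we fix a finite extension $\F/k$ and write $\cO=\F[[u]]$, $B^i=\fS^i_\F$ and $B=B^1$. We have $u_1=u_0(1-Xu_0^{e-1})$ in $B$. The second factor is a unit, since $X$ is nilpotent modulo $u_0$. So $uB^\bullet$ is a cosimplicial ideal. The quotient is the nerve of the commutative group scheme $\operatorname{Spec}\F\{X\}$, where $\F\{X\}$ is the divided power polynomial algebra.

A \emph{comodule} is an $\cO$-module $M$ with a stratification which is a filtered union of finitely generated stratified submodules. We write $\rho:M\to M\otimes_\cO B$ for the coaction, which is $p_1$-semilinear. The first differential of $C^\bullet(M)=M\otimes_\cO B^\bullet$ is
\[\Delta x=\rho(x)-x\otimes1.\]
The functor $C^\bullet$ is exact and commutes with filtered colimits.

\subsection{A complex with two terms}
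Choose $b_i\in B$ lifting $X^{[i]}$, with $b_0=1$. Then $B$ is the $u$-adic completion of $\bigoplus_i\cO b_i$. Put $\cD=\Hom_\cO(B,\cO)$, and let $\partial\in\cD$ be the coefficient of $b_1$.

As for any groupoid, the comultiplication of $B$ makes $\cD$ a ring containing $\cO$, and $\theta\in\cD$ acts on stratified modules by $(1\otimes\theta)\circ\rho$. Since $u_1/u_0$ is a unit, $u\cD=\cD u$. The quotient $\cD/u\cD$ is the dual algebra of the Hopf algebra $\F\{X\}$. On the regular representation $\F\{X\}$ the element $\partial$ acts as
\begin{equation}\label{regular}
(1-\beta X)\frac{d}{dX},\quad\text{which is surjective with kernel }\F.
\end{equation}
Multiplication by $\partial$ on $\cD/u\cD$ is the transpose of this operator, so its image is the augmentation ideal. Hence $\cD=\F+\partial\cD+\cD u$, and by iteration
\begin{equation}\label{division}
\cD=\cO+\partial\cD+u^j\cD\qquad\text{for all }j\ge1.
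\end{equation}

A \emph{lattice} in a Laurent crystal $D$ over $\F$ is a crystal $M\subset D$ with $M[1/u]=D$. If $M$ is a lattice, so is $u^jM$ for every $j\in\Z$.

\begin{lemma}\label{lattices}
Let $D$ be a Laurent crystal over $\F$.
\begin{enumerate}
\item $D$ contains a lattice, and so is a comodule. Every $\cD$-stable $\F((u))$-subspace of $D$ is a Laurent subcrystal.
\item $\dim_\F H^0(D)\le\rank D$.
\item If $V$ is an $\F_p$-representation and $H^0(D(V))\ne0$, then $V^{I_K}\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Expanding in the $b_i$ shows that a $\cD$-stable $\cO$-lattice or $\F((u))$-subspace $M\subset D$ satisfies $\rho(M)\subset M\otimes B$. The resulting matrix is invertible, because the inverse of a cocycle is its image under the involution of $B$ exchanging $p_0$ and $p_1$. Now take any $\cO$-lattice $M'$. Then $\{x:\cD x\subset M'\}$ is $\cD$-stable, and it lies between $u^cM'$ and $M'$ for large $c$.

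(2) First we show that $H^0(\F((u)))=\F$. We may assume $\F=k$. For $c\in\Z_p$, the maps $\fS\to A_{\inf}$ sending $u$ to $[\pi^\flat]$ and to $[\varepsilon^c\pi^\flat]$ induce a map $\fS^1\to A_{\inf}$. So $a(u_0)=a(u_1)$ implies $a(\varepsilon^c\pi^\flat)=a(\pi^\flat)$ for all $c$. A nonconstant Laurent series takes a given value only finitely often on the circle $|u|=|\pi^\flat|$, so $a$ is constant. In general, apply $\Delta$ to a shortest $\F((u))$-linear relation among elements of $H^0(D)$, normalized to have one coefficient equal to $1$. All its coefficients are then killed by $\Delta$, so lie in $\F$.

(3) Frobenius is injective and semilinear on the finite dimensional $k$-space $H^0(D(V))$. It has a nonzero fixed vector after a finite extension of $k$. Apply \eqref{comparison} over the corresponding unramified extension of $K$.
\end{proof}

\begin{lemma}\label{twoterm}
For every comodule $M$, the map
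\[(\mathrm{id},1\otimes\partial):C^\bullet(M)\longrightarrow[M\xrightarrow{\ \partial\ }M]\]
is a quasi-isomorphism. In particular $H^1(M)=M/\partial M$ functorially, and $H^i(M)=0$ for $i\ge2$.
\end{lemma}

\begin{proof}
It is a map of complexes since $\partial(1)=0$, and both sides are exact in $M$. Suppose that $uM=0$, so that $M$ is a representation of $\operatorname{Spec}\F\{X\}$. For a direct sum of copies of the regular representation the claim follows from \eqref{regular}. Every representation has a right resolution by such sums, so the claim holds for $M$. D\'evissage gives the case where $M$ is killed by a power of $u$. Inverse limits give the finitely generated case, as the transition maps are surjective. Filtered colimits give the general case.
\end{proof}

\subsection{Residues}
Let $D$ be a Laurent crystal over $\F$. A \emph{residue} on $D$ is a $u$-adically continuous $\F$-linear form $\lambda:D\to\F$ with $\lambda\circ\partial=0$. For a lattice $M$ put
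\[Q(M)=H^1(D/M)=D/(\partial D+M).\]
Its dual is the space of residues vanishing on $M$. The next statement is a weak form of Serre duality; compare the duality of Bhatt--Lurie for $F$-gauges over $\Z_p$ \cite{Bha22}.

\begin{prop}\label{factor}
Every nonzero residue on $D$ is the composite of a surjection $D\to\cL$ onto a Laurent crystal of rank one and a residue on $\cL$.
\end{prop}

\begin{proof}
Write $\lambda(x)=\operatorname{res}_{u=0}(\ell(x)\,du)$ with $\ell:D\to\F((u))$ linear over $\F((u))$. The hyperplane $D'=\ker\ell$ is the largest $\F((u))$-subspace killed by $\lambda$. By Lemma \ref{lattices} it suffices to show that $D'$ is $\cD$-stable.

Let $x\in D'$ and $\theta\in\cD$. By \eqref{division} we can write $\theta=a+\partial\theta'+u^j\theta''$. Then $\lambda(\theta x)=\lambda(u^j\theta''x)$. This vanishes for large $j$, because $\cD x$ lies in a lattice. So $\lambda$ kills $\cD D'$. Since $u\cD=\cD u$, the span $\cD D'$ is an $\F((u))$-subspace. Therefore $\cD D'\subset D'$.
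\end{proof}

\begin{cor}\label{finite}
\begin{enumerate}
\item The space of residues on $D$ has dimension at most $\rank D$. In particular $\dim_\F Q(M)\le\rank D$ for every lattice $M$.
\item Any two Laurent crystals of rank one which carry nonzero residues are isomorphic.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\lambda_1,\dots,\lambda_s$ be independent residues on $D$. Their sum is a residue on $D^{\oplus s}$, so it factors through a map $(f_1,\dots,f_s):D^{\oplus s}\to\cL$ with $\cL$ of rank one. The $f_i\in H^0(D^\vee\otimes\cL)$ are independent, so $s\le\rank D$ by Lemma \ref{lattices}(2). For (2), apply Proposition \ref{factor} to the direct sum of the two crystals. Both summands map nontrivially to $\cL$.
\end{proof}

Let $V$ be an $\F_p$-representation, and call a lattice $M\subset D(V)$ \emph{small} if $\varphi(M)\subset uM$. For any lattice $M$, the lattice $u^jM$ is small for large $j$. If $M$ is small, then $\varphi$ is topologically nilpotent on each $C^i(M)$, so $\varphi-1$ is bijective there. Thus \eqref{comparison} gives
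\begin{equation}\label{small}
R\Gamma(G_K,V)\cong C^\bullet(D(V)/M)^{\varphi=1},\qquad H^2(G_K,V)\cong Q(M)/(\varphi-1).
\end{equation}
As $H^2(G_K,\mu_p)\ne0$, the crystal $D(\mu_p)$ carries a nonzero residue. So the crystal $\cL$ in Proposition \ref{factor} is always $D(\mu_p)\otimes_k\F$. With Lemma \ref{lattices}(3) we obtain:

\begin{cor}\label{noresidue}
If $D_\F(V)$ carries a nonzero residue, then $(V^\vee(1))^{I_K}\ne0$.
\end{cor}

\subsection{Invariant polar parts}

\begin{theorem}\label{generation}
Let $D$ be a Laurent crystal of Galois type and $M\subset D$ a lattice. Then $H^0(D/M)$ generates $D/M$ as an $\cO$-module.
\end{theorem}

\begin{proof}
Viewed over $k$, the crystal $D_\F(V)$ is a direct summand of $D(V)$. So we may assume that $\F=k$ and $D=D(V)$ for an $\F_p$-representation $V$. We may also shrink $M$, and so assume that it is small.

If $H^0(D/M)$ is finite, then $V=0$. Indeed, $H^1(D/M)$ is finite by Corollary \ref{finite}, so the Euler characteristic of $R\Gamma(G_K,V)$ vanishes by \eqref{small}. By Tate's formula it equals $-[K:\Q_p]\dim V$.

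Now let $N/M$ be the submodule generated by $H^0(D/M)$. Then $N$ is stable under $\cD$ and $\varphi$. The same holds for $D'=\bigcap_ju^jN$, the largest $k((u))$-subspace of $N$. Frobenius remains \'etale on $D''=D/D'$, so $D''=D(V'')$ for some $V''$. The image $M''$ of $M$ is a small lattice in $D''$. The submodule $N/D'$ is open and contains no line. It is therefore bounded, by compactness of the unit sphere of $D''$. Consider
\[H^0(D/M)\longrightarrow H^0(D''/M'')\longrightarrow Q(M\cap D').\]
The image of the first map lies in the finite group $(N/D')/M''$, and the last term is finite. So $H^0(D''/M'')$ is finite. By the previous paragraph $V''=0$, that is, $N=D$.
\end{proof}

We shall also need lattices of a prescribed shape.

\begin{lemma}\label{shape}
Let $D$ be of Galois type and of rank $d$. For all $a_1,\dots,a_d\in\Z$ and $\nu\ge1$ there is a lattice $M\subset D$ such that
\[M/u^\nu M\cong\bigoplus_iu^{a_i}\cO/u^{a_i+\nu}\cO\]
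as comodules.
\end{lemma}

\begin{proof}
Write $D=D_\F(V)$. Choose a lattice and a basis in each factor of $D(V)$. This gives a cocycle $U\in\GL_d((\fS^1/p)\otimes_{\F_p}\F)$. Modulo $u$, the entries of $U-1$ lie in the ideal generated by the $X^{[i]}$ with $i\ge1$. These elements have zero $p$-th power. Hence $\varphi(U)\equiv1$ modulo $u$, and $\varphi^{m+1}(U)\equiv1$ modulo $u^{p^m}$.

Since $\varphi^*D(V)\cong D(V)$, the matrix $\varphi^{m+1}(U)$ is the cocycle of $D(V)$ in another basis. Let $(e_i)$ be the induced basis of $D$. For large $m$ the cocycle in the basis $(u^{a_i}e_i)$ is congruent to $\diag((u_1/u_0)^{a_i})$ modulo $u^\nu$.
\end{proof}

\section{Obstructions and the extension theorem}\label{sec:ext}

The goal of this section is the following result.

\begin{theorem}\label{extension}
Let $R$ be a coefficient ring with residue field $\F$, and let $D$ be a Laurent crystal over $R$ whose reduction $\overline D$ is of Galois type. Let $\overline M\subset\overline D$ be a lattice, let $n\ge1$, and let $\fN$ be a crystal modulo $E^n$ over $R$ with $\fN\otimes_R\F\cong\overline M/E^n$. There are a finite flat local $R$-algebra $R'$ and a crystal $\fM$ over $R'$, lifting the base change of $\overline M$, such that
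\[\fM_\et\cong D\otimes_RR'\qquad\text{and}\qquad\fM/E^n\cong\fN\otimes_RR'.\]
If $\End(\overline D)$ carries no nonzero residue, one can take $R'=R$.
\end{theorem}

\subsection{The obstruction equations}
Choose a basis of $\overline M$, with cocycle $\overline U$, and lift it to bases of $D$ and of $\fN$. Let $U\in\GL_d(\cE^1_R)$ be the cocycle of $D$. Choose $U_0\in\GL_d(\fS^1_R)$ lifting both $\overline U$ and the cocycle of $\fN$. Thus $U\equiv U_0$ modulo $\fm_R$, and $U_0$ is a cocycle modulo $E^n$.

Let $G$ be $\GL_d$ or $\SL_d$. In the second case we assume that $\det U=\det U_0$. For a local map of coefficient rings $R\to S$, write $G_n(\fS^i_S)$ for the kernel of reduction modulo $E^n$, and put
\[\Lat(S)=\{g\in G(\cE_S):\ g\equiv1\bmod\fm_S,\ \ U^gU_0^{-1}\in G_n(\fS^1_S)\}.\]
This set is the inverse limit of its values on the Artinian quotients of $S$. For $g\in\Lat(S)$, the cocycle $U^g$ defines a crystal over $S$ with the properties in Theorem \ref{extension}. So we look for a finite flat $R'$ with $\Lat(R')\ne\emptyset$.

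Put $\nu=en$. Let $\fg$ be $\End(\overline D)$ or its trace zero part, according to $G$, and let $\fh=\fg\cap u^\nu\End(\overline M)$. The coaction is $\rho(\xi)=\overline Up_1(\xi)\overline U^{-1}$. Put $Q=H^1(\fg/\fh)$. By Corollary \ref{finite} it has finite dimension $r$. We fix a basis of $Q$.

\begin{lemma}\label{obstruction}
Let $S'\to S$ be a surjection of Artinian local $R$-algebras with residue field $\F$, whose kernel $\fa$ is killed by $\fm_{S'}$. Each $g\in\Lat(S)$ has a class $\ob(g,S')\in Q\otimes_\F\fa$. It is functorial in $(S'\to S)$, and it vanishes if and only if $g$ lifts to $\Lat(S')$.
\end{lemma}

\begin{proof}
Lift $g$ to $g'\in G(\cE_{S'})$, and lift $U^gU_0^{-1}$ to $H\in G_n(\fS^1_{S'})$. For $\SL_d$ this is done by lifting in $\GL_d$ and dividing one row by the determinant. Put $U'=HU_0$ and write
\begin{equation}\label{defZ}
U^{g'}=(1+Z)\,U',\qquad Z\in C^1(\fg)\otimes\fa.
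\end{equation}
The left side is a cocycle, so
\[U'_{02}(U'_{01}U'_{12})^{-1}=1+Z_{01}+\overline U_{01}Z_{12}\overline U_{01}^{-1}-Z_{02}=1+dZ.\]
The left side of this identity is integral and congruent to $1$ modulo $E^n$. Since $\cE^2_{S'}/E^n\fS^2_{S'}$ is flat over $S'$, we get $dZ\in C^2(\fh)\otimes\fa$. Let $\ob(g,S')$ be the class of $Z$.

Changing $H$ adds an arbitrary element of $C^1(\fh)\otimes\fa$ to $Z$. Replacing $g'$ by $g'(1+\xi)$, with $\xi\in\fg\otimes\fa$, adds $\Delta\xi$. So the class is well defined, and it vanishes exactly when some choice gives $Z=0$. Functoriality is clear from \eqref{defZ}.
\end{proof}

\begin{lemma}\label{equations}
Let $m\ge1$ and let $g\in\Lat(\F[x_1,\dots,x_r]/(x)^m)$, where $R$ acts through $\F$. Suppose that the $r$ forms of degree $m$ which are the coordinates of $\ob(g,\F[x]/(x)^{m+1})$ have no common zero in $\overline\F^{\,r}\setminus\{0\}$. Then $\Lat(R')\ne\emptyset$ for some finite flat local $R$-algebra $R'$. If $r=0$, then $\Lat(R)\ne\emptyset$.
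\end{lemma}

\begin{proof}
If $r=0$ there are no obstructions, and we lift $1\in\Lat(\F)$ step by step. Assume $r>0$. Let $P=R[[x_1,\dots,x_r]]$, with maximal ideal $\fn$, and let $J_0=\fm_RP+(x)^m$. We construct vectors $h^{(i)}\in J_0^{\oplus r}$, ideals $J_i=(h^{(i)})+\fn^iJ_0$ and compatible points $g_i\in\Lat(P/J_i)$ such that
\begin{itemize}
\item $\ob(g_i,P/\fn J_i)$ is represented by $A_ih^{(i)}$ for some $A_i\in\GL_r(P)$;
\item $h^{(i+1)}\equiv h^{(i)}$ modulo $\fn^{i+1}J_0$.
\end{itemize}
Take $g_0=g$, and let $h^{(0)}$ represent its obstruction.

Given the data at stage $i$, put $J_{i+1}=(h^{(i)})+\fn^{i+1}J_0=(h^{(i)})+\fn J_i$. The obstruction of $g_i$ vanishes in $J_i/J_{i+1}$, so $g_i$ lifts to some $g_{i+1}\in\Lat(P/J_{i+1})$. Let $f$ represent $\ob(g_{i+1},P/\fn J_{i+1})$. Functoriality for $P/\fn J_{i+1}\to P/\fn J_i$ gives
\[f\equiv A_ih^{(i)}\quad\text{modulo }\fn J_i=\fn\,(h^{(i)})+\fn^{i+1}J_0.\]
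So $f=A_{i+1}h^{(i)}+w$, where $A_{i+1}\equiv A_i$ modulo $\fn$ and $w$ has entries in $\fn^{i+1}J_0$. Put $h^{(i+1)}=h^{(i)}+A_{i+1}^{-1}w$. This completes the induction.

Let $h=\lim h^{(i)}$ and $R'=P/(h)$. Then $J_i=(h)+\fn^iJ_0$, so the $g_i$ define a point of $\Lat(R')$. By functoriality for $P/\fn J_0\to\F[x]/(x)^{m+1}$, the images of the entries of $h$ in $\F[[x]]$ have the given forms as leading terms. They are therefore a system of parameters, and hence a regular sequence. It follows that $R'$ is finite and flat over $R$.
\end{proof}

\subsection{The case of rank one}
Let $G=\GL_1$. Then $\fg=\F((u))$, $\fh=u^\nu\cO$ and $r\le1$.

\begin{prop}\label{rankone}
If $d=1$, there is a finite flat local $R$-algebra $R'$ with $\Lat(R')\ne\emptyset$.
\end{prop}

The proof uses Witt vectors. Take $\F=k$ for the moment, and define complexes
\[C_j=W_j(B^\bullet[1/u])\big/W_j(u^\nu B^\bullet).\]
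Thus $C_1=C^\bullet(\fg/\fh)$. The $j$-th power of Verschiebung and truncation give exact sequences $0\to C_1\to C_{j+1}\to C_j\to0$, compatible with the Witt vector Frobenius $\varphi$.

\begin{lemma}\label{witt}
If $H^1(C_1)\ne0$, then the boundary map $H^0(C_j)\to H^1(C_1)$ is nonzero for some $j\ge1$.
\end{lemma}

\begin{proof}
Put $Q_j=H^1(C_j)$. By Lemma \ref{twoterm} and induction, $C_j$ has no cohomology in degrees $\ge2$.

The $\delta$-structure gives a Frobenius equivariant map $(\fS^\bullet/p^j)[1/E]\to W_j(B^\bullet[1/u])$. On the $i$-th graded pieces of the $p$-adic and Verschiebung filtrations it is $\varphi^i$. So it becomes a quasi-isomorphism after applying $(-)^{\varphi=1}$. Moreover $\varphi-1$ is bijective on $W_j(u^\nu B^\bullet)$. Hence \eqref{comparison} gives
\begin{equation}\label{H2}
H^2(G_{K'},\Z/p^j)\cong\big(Q_j\otimes_{W(k)}W(k')\big)/(\varphi-1)
\end{equation}
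for every finite unramified $K'/K$ with residue field $k'$.

Since $Q_1\ne0$, Corollary \ref{noresidue} shows that $\mu_p\subset K'$ for some such $K'$. Then $H^2(G_{K'},\F_p)\ne0$. By \eqref{H2}, $\varphi$ is nonzero on the line $Q_1$, so it is bijective there.

Suppose that all the boundary maps vanish. Then the sequences $0\to Q_1\to Q_{j+1}\to Q_j\to0$ are exact. So $Q_j$ has length $j$ over $W(k)$, and $\varphi$ is bijective on it. By Lang's theorem, for a suitable $k'$ the kernel of $\varphi-1$ on the finite group $Q_j\otimes W(k')$ has order $p^j$. The cokernel has the same order. By \eqref{H2} and Tate duality, $\mu_{p^j}\subset K'$. This is impossible for large $j$, because $K'$ has ramification index $e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rankone}]
We may assume $r=1$. Since $Q=H^1(C_1)\otimes_k\F$, Lemma \ref{witt} applies. Choose $w=(w_i)\in W(k((u)))$ whose truncation represents a class of $H^0(C_j)$ with nonzero boundary. Write $z=(z_i)=p_1(w)-p_0(w)$. Then $z_i\in u^\nu B$ for $i<j$, and $z_j$ represents the boundary.

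Let $\AH(y)=\exp(\sum_iy^{p^i}/p^i)$ be the Artin--Hasse series. For any $\F_p$-algebra $A$, the map $w\mapsto\prod_i\AH(w_ix^{p^i})$ is a homomorphism $W(A)\to1+xA[[x]]$. Let $g$ be the image of our $w$. Then
\[\frac{p_1(g)}{p_0(g)}\equiv(1+z_jx^{p^j})\prod_{i<j}\AH(z_ix^{p^i})\pmod{x^{p^j+1}}.\]
The product over $i<j$ is integral and congruent to $1$ modulo $u^\nu$. So $g\in\Lat(\F[x]/x^{p^j})$, and its obstruction is $[z_j]\otimes x^{p^j}\ne0$. Now apply Lemma \ref{equations}.
\end{proof}

\subsection{The quadratic obstruction}
Let $G=\SL_d$ with $d\ge2$, and put $\cT=H^0(\fg/\fh)$. We represent its elements by $\xi\in\fg$ with $\Delta\xi\in C^1(\fh)$. Since $[\fh,\fh]\subset\fh$, the map
\[\operatorname{ad}\xi:\fh\to\fg/\fh\]
depends only on the class of $\xi$ and is a map of comodules. Let $\delta:\cT\to H^1(\fh)$ be the boundary map, and define $b:\cT\times\cT\to Q$ by
\[b(\xi,\eta)=H^1(\operatorname{ad}\xi)(\delta\eta)=\text{the class of }[\xi,\Delta\eta].\]
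The identity $\Delta[\xi,\eta]=[\xi,\Delta\eta]+[\Delta\xi,\eta]+[\Delta\xi,\Delta\eta]$ shows that $b$ is symmetric.

\begin{lemma}\label{secondorder}
Let $\xi_1,\dots,\xi_s\in\cT$ and $\xi=\sum x_a\xi_a$. Then $1+\xi\in\Lat(\F[x]/(x)^2)$, and its obstruction over $\F[x]/(x)^3$ is $-\frac12b(\xi,\xi)$.
\end{lemma}

\begin{proof}
Modulo $(x)^3$ the matrix $g'=1+\xi+\frac12\xi^2$ has determinant $1$, and
\begin{align*}
\overline U^{g'}\overline U^{-1}&=\big(1-\xi+\tfrac12\xi^2\big)\big(1+(\xi+\Delta\xi)+\tfrac12(\xi+\Delta\xi)^2\big)\\
&=\big(1-\tfrac12[\xi,\Delta\xi]\big)\big(1+\Delta\xi+\tfrac12(\Delta\xi)^2\big).
\end{align*}
The last factor lies in $G_n$. Compare with \eqref{defZ}.
\end{proof}

\begin{theorem}\label{quadratic}
For every nonzero linear form $\lambda:Q\to\F$, the bilinear form $\lambda\circ b$ has infinite rank.
\end{theorem}

\begin{proof}
Regard $\lambda$ as a residue on $\fg$ which vanishes on $\fh$. For $\xi\in\cT$ define a continuous linear form on $\fh$ by $\lambda_\xi(y)=\lambda([\xi,y])$. By Lemma \ref{twoterm},
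\[\lambda(b(\xi,\eta))=\lambda_\xi(\partial\eta).\]
Here $\partial\eta$ runs through all of $\fh\cap\partial\fg$ as $\eta$ runs through the representatives of elements of $\cT$. We must show that the restrictions of the $\lambda_\xi$ to $\fh\cap\partial\fg$ span a space of infinite dimension.

The $\lambda_\xi$ themselves span a space of infinite dimension. Otherwise they would all vanish on $u^j\fh$ for a single $j$. Then $\lambda([a\xi,y])=\lambda_\xi(ay)=0$ for all $a\in\cO$, $\xi\in\cT$ and $y\in u^j\fh$. The crystal $\fg$ is of Galois type, so the elements $a\xi$ span $\fg/\fh$ by Theorem \ref{generation}. Hence $\lambda$ kills the span $[\fg,u^j\fh]=[\fg,\fg]$. This is all of $\fg$, since $\mathfrak{sl}_d$ is perfect in odd characteristic. That contradicts $\lambda\ne0$.

On the other hand, a continuous linear form on $\fh$ which vanishes on $\fh\cap\partial\fg$ is a linear form on a subspace of $\fg/\partial\fg$. Any extension of it to $\fg/\partial\fg$ is a residue on $\fg$, because $\fh$ is open. By Corollary \ref{finite}, such forms on $\fh$ make up a space of finite dimension. So restriction to $\fh\cap\partial\fg$ has finite dimensional kernel on the span of the $\lambda_\xi$.
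\end{proof}

\begin{cor}\label{parameters}
After a finite extension of $\F$, there are $\xi_1,\dots,\xi_r\in\cT$ such that $b(\xi,\xi)\ne0$ for every $\xi=\sum x_a\xi_a$ with $x\in\overline\F^{\,r}\setminus\{0\}$.
\end{cor}

\begin{proof}
We may assume $r\ge1$. The formation of $\cT$, $Q$ and $b$ commutes with finite extensions of $\F$. For a finite dimensional $\cT'\subset\cT$, consider the closed subset of the projective space of nonzero forms $\lambda$ on $Q$ where $\lambda\circ b|_{\cT'}$ has rank less than $2r-1$. These subsets decrease as $\cT'$ grows. By Theorem \ref{quadratic}, applied over finite extensions of $\F$, no $\overline\F$-point lies in all of them. So one of them is empty. Fix such a $\cT'$, of dimension $s$.

Consider $q(\xi)=b(\xi,\xi)$ as a morphism of affine spaces $\cT'\to Q$. Its differential at $\xi$ is $2b(\xi,\cdot)$. It fails to be surjective only if $\xi$ lies in the radical of some $\lambda\circ b|_{\cT'}$. The union of these radicals has dimension at most $(r-1)+(s-2r+1)=s-r$. Away from it $q$ is smooth. So the cone $q^{-1}(0)$ has dimension at most $s-r$, and a general subspace of dimension $r$ meets it only at $0$.
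\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
If $\End(\overline D)$ carries no nonzero residue, then $r=0$ for $G=\GL_d$, and Lemma \ref{equations} gives $R'=R$.

In general, first apply Proposition \ref{rankone} to the pair $(\det U,\det U_0)$. After a finite flat local extension of $R$ we obtain $g_0\in\cE_R^\times$ and $h\in1+E^n\fS^1_R$, both congruent to $1$ modulo $\fm_R$, with $(\det U)^{g_0}=h\det U_0$. Change the basis of $D$ by $\diag(g_0,1,\dots,1)$, and replace $U_0$ by $\diag(h,1,\dots,1)U_0$. Now $\det U=\det U_0$. If $d=1$ we are done.

If $d\ge2$, take $G=\SL_d$. Make the finite \'etale extension of $R$ needed for Corollary \ref{parameters}. By Lemma \ref{secondorder}, the point $1+\sum_ax_a\xi_a$ satisfies the hypothesis of Lemma \ref{equations} with $m=2$. That lemma gives $R'$.
\end{proof}

\section{Representations associated to integral prismatic crystals}\label{sec:rep}

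\subsection{Essential image of the \'etale realization}

\begin{proof}[Proof of Theorem \ref{main}]
Let $R$ be a factor of $W(k)\otimes\Lambda$, and let $D$ be the corresponding factor of $D(T)$. By Lemma \ref{shape}, $\overline D$ has a lattice $\overline M$ with $\overline M/E$ trivial. Apply Theorem \ref{extension} with $n=1$ and $\fN$ trivial.

If $\Hom_{I_K}(\overline T,\overline T(1))=0$, then $\End(\overline D)$ carries no nonzero residue by Corollary \ref{noresidue}. So no extension is needed for any factor.

In general, first make a finite \'etale extension so that the residue field of $\Lambda$ contains $k$. All factors $R$ are then isomorphic to $\Lambda$ as $\Lambda$-algebras. Take for $\Lambda'$ a local factor of the tensor product over $\Lambda$ of the resulting algebras $R'$. The last assertion of the theorem is Example \ref{necessary} below.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
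For (1), note that a nonzero finite flat $\Z_p$-algebra maps to some $\cO_L$. Forgetting the action of $\cO_L$ gives the statement about $T^{\oplus m}$. In (2) the ring $\Lambda'$ is Artinian, so $\fM_\et=\fM[1/E]$ without completion. The Frobenius of $D(T\otimes\Lambda')$ then satisfies (b).

For (3), evaluate the crystal of (1) at the prism $(\Z_p[[q-1]],[p]_q)$, on which $\Gamma$ acts. The value is an $\cO_L[[q-1]]$-module which is finite free over $\Z_p[[q-1]]$, hence free. It is a $\Gamma$-stable lattice in the value of $D(T\otimes\cO_L)$. The latter is the $(\varphi,\Gamma)$-module of $T\otimes\cO_L$ by \cite{Wu21}, up to a Frobenius pullback, which does not change its isomorphism class.
\end{proof}

\begin{example}\label{necessary}
Let $K$ be the unramified extension of degree $p$ of $K_1=\Q_p(\mu_p)$, and choose $\pi\in K_1$. We construct a character $\eta:G_K\to1+p\Z_p$ such that $D(\eta)$ is not the \'etale realization of any integral crystal.

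Work first over $K_1$, so that $\cO=\F_p[[u]]$. The lattice $u\cO$ is small and $H^2(G_{K_1},\F_p)\ne0$. By \eqref{small} and Corollary \ref{finite}, $Q(u\cO)=\F_p$ with $\varphi=1$, and $H^1(G_{K_1},\F_p)\to Q(u\cO)$ is surjective. Frobenius on $B^\bullet/u$ factors through the constant cosimplicial ring $\F_p$, so it kills $H^1(\cO/u\cO)$. Hence $Q(u\cO)\to Q(\cO)$ is injective. So some $\chi\in H^1(G_{K_1},\F_p)$ has nonzero image under
\[H^1(G_{K_1},\F_p)\longrightarrow H^1(\cO[1/u])\longrightarrow Q(\cO).\]

Now restrict to $K$. The image of $\chi$ is still nonzero, because $Q(\cO)$ is replaced by $Q(\cO)\otimes k$. The restriction map $H^2(G_{K_1},\Z_p)\to H^2(G_K,\Z_p)$ is dual to the norm on $\mu_{p^\infty}(K)=\mu_p$, so it is zero. Hence $\chi|_{G_K}$ lifts to $\tilde\chi:G_K\to\Z_p$. Put $\eta=\exp(p\tilde\chi)$.

Suppose that $D(\eta)=\fM_\et$. The reduction of $\fM$ is a lattice $u^ak[[u]]$ in $k((u))$. So $\fM^{\otimes e}\otimes\cI^{-a}$ has \'etale realization $D(\eta^e)$ and reduction $k[[u]]$. In a basis reducing to $1$, its cocycle modulo $p^2$ is $1+pZ$ with $Z\in B$. The class of $Z$ in $H^1(k((u)))$ is the difference of the extensions $D(\eta^e)/p^2$ and $D(\Z/p^2)$. Up to sign it is therefore the image of $e\chi$. As $Z$ is integral, $e\chi$ maps to zero in $Q(k[[u]])$. This is a contradiction, since $e=p-1$.
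\end{example}

\subsection{Essential image of the de Rham realization}
Identify $\fS[1/p]^\wedge_E$ with $K[[t]]$, where $t=E(u)$. We use two known classifications.
\begin{itemize}
\item By \cite[Theorem 3.5]{MW21}, crystals modulo $E$ over $W(k)$ are equivalent to finite free $\cO_K$-modules with an endomorphism $A$ such that $\prod_{i=0}^{m}(A+i\beta)\to0$. The cocycle is
\begin{equation}\label{HT}
U_A=\sum_{m\ge0}\Big(\prod_{i=0}^{m-1}(A+i\beta)\Big)X^{[m]}.
\end{equation}
\item By \cite{GMW22}, evaluation at $\fS$ identifies de Rham crystals with finite free $K[[t]]$-modules with a logarithmic connection whose exponents lie in $\Z+\beta^{-1}\fm_{\overline K}$. This is compatible with reduction modulo $t^n$. The connection acts modulo $t$ by $\Theta=-A/\beta$. The \emph{exponents} are the eigenvalues of $\Theta$, and they are the Sen weights.
\end{itemize}

We recall two classical facts about logarithmic connections over $K[[t]]$, which hold over any field of characteristic zero. To extend a horizontal map $\cM'\to\cM$ from modulo $t^i$ to modulo $t^{i+1}$, one solves an equation $(\Theta+i)f-f\Theta'=\text{(known terms)}$. This is possible if no exponent of $\cM'$ exceeds an exponent of $\cM$ by $i$. Consequently:
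\begin{itemize}
\item[(C1)] If $n\ge1$ exceeds every integer which is a difference of two exponents of $\cM$, then $\cM/t^n$ determines $\cM$ up to isomorphism.
\item[(C2)] $\cM$ has a filtration by saturated subconnections such that $\Theta$ has irreducible characteristic polynomial on each graded piece.
\end{itemize}
For (C2), choose an exponent $\alpha$ such that no $\alpha-i$ with $i\ge1$ is an exponent. Take a simple $\Theta$-submodule $S\subset\cM/t$ having $\alpha$ as an eigenvalue. The inclusion extends to a horizontal map $S[[t]]\to\cM$ with saturated image, and one proceeds by induction. Conjugate exponents never differ by a nonzero integer, so (C1) applies to the graded pieces with $n=1$.

In the next two lemmas $R$ is the ring of integers in a finite extension of $W(k)[1/p]$, with uniformizer $\varpi$.

\begin{lemma}\label{lift}
Every crystal $\fN$ modulo $E$ over $R$ is of the form $\fM/E$ for a crystal $\fM$ over $R$. If $\overline M$ is a crystal over $\F$ with $\overline M/E\cong\fN/\varpi$, one can arrange that $\fM/\varpi\cong\overline M$.
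\end{lemma}

\begin{proof}
The obstruction to lifting a cocycle over $\F$ from modulo $u^j$ to modulo $u^{j+1}$ lies in $H^2$ of a comodule. It vanishes by Lemma \ref{twoterm}. So some $\overline M$ as in the statement exists. In compatible bases, the cocycles of $\overline M$ and $\fN$ glue to a cocycle modulo $(\varpi)\cap(E)=(\varpi E)$. The obstruction to lifting from modulo $\varpi^iE$ to modulo $\varpi^{i+1}E$ lies in $H^2(u^e\End(\overline M))=0$. Pass to the limit.
\end{proof}

\begin{lemma}\label{glue}
Let $\cM$ be a de Rham crystal with an action of $R[1/p]$. Suppose that it has a filtration with graded pieces $(\fM_1)_\dR,\dots,(\fM_s)_\dR$, where the $\fM_i$ are crystals over $R$. For every $n\ge1$ there is a crystal $\fM$ over $R$ such that
\[\fM_\dR/E^n\cong\cM/E^n\qquad\text{and}\qquad\fM/\varpi\cong\bigoplus_i\fM_i/\varpi.\]
\end{lemma}

\begin{proof}
By induction there is such a crystal $\fM'$ for the kernel of $\cM\to(\fM_s)_\dR$. Put $\mathfrak H=\fM_s^\vee\otimes\fM'$. Then $\cM/E^n$ is given by a class $c\in H^1(\mathfrak H/E^n)[1/p]$. Multiplying $c$ by a power of $p$ does not change the middle term of the extension. So we may assume that $c$ comes from $\varpi H^1(\mathfrak H/E^n)$.

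The terms of $C^\bullet(E^n\mathfrak H)$ are $\varpi$-complete and $\varpi$-torsion free, so $H^2(E^n\mathfrak H)=0$ by Lemma \ref{twoterm}. Hence $c$ lifts to $\varpi H^1(\mathfrak H)$. Let $\fM$ be the corresponding extension of $\fM_s$ by $\fM'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maindR}]
(1) Take $R=W(k)$, and let $\cM$ be the de Rham crystal given by Theorem \ref{GMW}. Filter it as in (C2). On each graded piece modulo $t$, the operator $A=-\beta\Theta$ has integral eigenvalues, so it preserves an $\cO_K$-lattice. This lattice is a crystal modulo $E$, and it lifts to a crystal $\fM_i$ by Lemma \ref{lift}. By (C1), $(\fM_i)_\dR$ is the given graded piece. Lemma \ref{glue}, with $n$ as in (C1) for $\cM$, gives $\fM$ with $\fM_\dR\cong\cM$.

(2) Enlarge $L$ so that it contains all conjugates of $K$ and of the Sen weights. As in the proof of Theorem \ref{main}, we may treat one factor $R=\cO_L$ of $W(k)\otimes\cO_L$ at a time. Let $D$ and $\cM$ be the corresponding factors of $D(T)$ and of the de Rham crystal of $W$. Write $E=\prod_\sigma(u-\pi_\sigma)$ over $R$. Then $\cM$ is a free module with connection over $\prod_\sigma L[[t]]$. Applying (C2) in each factor, we filter $\cM$ with graded pieces free of rank one.

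Let $(s_\sigma)_\sigma$ be the exponents of one graded piece. By hypothesis $s_\sigma\equiv k_\sigma$ modulo $\varpi$ for some integers $k_\sigma$. Put $a=\sum_\sigma k_\sigma$ and
\[A=-\sum_\sigma s_\sigma\frac{E(u)}{u-\pi_\sigma}\in R[u]/E=\cO_K\otimes_{W(k)}R.\]
Then $-A/\beta$ takes the value $s_\sigma$ at $\pi_\sigma$, and
\[A+i\beta\equiv(ie-a)\,u^{e-1}\pmod\varpi.\]
So \eqref{HT} converges and defines a crystal of rank one modulo $E$ over $R$. Modulo $\varpi$ we have $U_A=(1-Xu^{e-1})^a=(u_1/u_0)^a$. Indeed, for $e=1$ this is the binomial expansion, and for $e>1$ both sides equal $1-aXu^{e-1}$ modulo $u^e$. By Lemma \ref{lift} and (C1), the graded piece is the de Rham realization of a crystal with reduction $u^a\F[[u]]$.

Choose $n$ as in (C1) for $\cM$. Lemma \ref{glue} gives a crystal $\fM_0$ over $R$ with $(\fM_0)_\dR/E^n\cong\cM/E^n$ and $\fM_0/\varpi\cong\bigoplus_iu^{a_i}\F[[u]]$. Lemma \ref{shape} gives a lattice $\overline M\subset\overline D$ with $\overline M/E^n\cong\fM_0/(\varpi,E^n)$. Apply Theorem \ref{extension} with $\fN=\fM_0/E^n$, and map the resulting algebra $R'$ to some $\cO_{L'}$. We obtain a crystal $\fM$ with $\fM_\et\cong D\otimes\cO_{L'}$ and $\fM_\dR/E^n\cong(\cM\otimes L')/E^n$. By (C1), $\fM_\dR\cong\cM\otimes L'$.
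\end{proof}

\begin{remark}\label{restriction}
In Theorem \ref{maindR}(2) one cannot allow all nearly de Rham $W$ for every $K$. Let $d=1$. By Lemma \ref{shape}, every lattice in a Laurent crystal of Galois type is congruent modulo $E$ to some $u^a\F[[u]]$. So the operator $A$ of $\fM/E$ must lie in $\F_p\,u^{e-1}$ modulo $\varpi$. If $e\ge3$, this excludes the nearly de Rham representation of rank one with $A=\pi$, whatever $T$ is.
\end{remark}

\end{document}
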